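\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\dim_{\mathrm H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\e}{\epsilon}

\title[Projections of lattices and approximation on curves]{On exceptional projections of lattices and simultaneous approximation on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a smooth curve in $\R^n$ with non-vanishing Wronskian. We prove that for $1/n\le\lambda<3/(2n-1)$, the simultaneously $\lambda$-approximable points of $f$ form a set of Hausdorff dimension $(n+1)/(1+\lambda)-(n-1)$. The lower bound was known, and the upper bound was conjectured by Beresnevich.

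We obtain this from an exceptional set estimate of Kaufman type. If a lattice looks $t$-dimensional, $t\ge k-\frac12$, then its projections to the osculating $k$-planes of a non-degenerate curve have the expected size, outside a set of parameters of dimension $\max\{\frac12,1-|t-k|\}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

For an interval $I$, a map $f\colon I\to\R^n$ and $\lambda>0$, let $\mathcal S_f(\lambda)$ be the set of $x\in I$ such that $|qf(x)-p|<q^{-\lambda}$ for infinitely many $(q,p)\in\mathbb N\times\Z^n$.

\begin{thm}\label{t:curves}
Let $n\ge2$ and $f\in C^n(I;\R^n)$, and assume that $\det(f',\dots,f^{(n)})$ has at most countably many zeros. Then, for all $\lambda\ge1/n$,
\[
\Hd\mathcal S_f(\lambda)\le\max\Big\{\frac{n+1}{1+\lambda}-(n-1),\ \frac12\Big\}.
\]
If $f$ is smooth and $\frac1n\le\lambda<\frac3{2n-1}$, then $\Hd\mathcal S_f(\lambda)=\frac{n+1}{1+\lambda}-(n-1)$.
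\end{thm}

This covers every analytic curve which is not contained in a hyperplane. It is the case $k=n$ of a theorem on orthogonal projections. A \emph{Frenet frame} on a compact interval $I$ is a $C^1$ orthonormal frame $e_0,\dots,e_{N-1}$ of $\R^N$ such that
\[
e_j'=\varkappa_je_{j+1}-\varkappa_{j-1}e_{j-1},
\]
where $\varkappa_0,\dots,\varkappa_{N-2}$ are continuous and nowhere zero, and $\varkappa_{-1}=\varkappa_{N-1}=0$. Fix such a frame and $1\le k<N$. Let $\Pi_x$ be the orthogonal projection to $\operatorname{span}\{e_0(x),\dots,e_{k-1}(x)\}$.

\begin{thm}\label{t:flags}
For $\lambda>0$, the set of $x\in I$ such that $|\Pi_xv|\le|v|^{-\lambda}$ for infinitely many $v\in\Z^N$ has Hausdorff dimension at most
\[
\max\Big\{\frac N{1+\lambda}-(k-1),\ \frac12\Big\}.
\]
\end{thm}

Both results are consequences of the following $\delta$-discretised projection theorem. Its terminology is recalled in Section \ref{s:prelim}.

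\begin{thm}\label{t:main}
Let $t\in[k-\frac12,N]$, $\max\{\frac12,1-|t-k|\}<s\le1$ and $\eta>0$. There is $\e>0$ such that the following holds for all small $\delta>0$. Let $\Lambda\subset\R^N$ be a lattice such that $A=\Lambda\cap B(0,1)$ is a $(\delta,t,\delta^{-\e})$-set, and let $X\subset I$ be a $(\delta,s,\delta^{-\e})$-set. Then some $x\in X$ satisfies
\[
|\Pi_x(A)|_\delta\ge\delta^{\eta-\min\{t,k\}}.
\]
\end{thm}

\begin{remark}
The term $\frac12$ cannot be dropped from Theorem \ref{t:curves}. For $f(x)=(x,x^2)$, Jarn\'ik's theorem gives $\Hd\mathcal S_f(\lambda)\ge1/(1+\lambda)$, which exceeds the first term when $\lambda>1$. We do not prove Theorem \ref{t:main} for arbitrary $(\delta,t)$-sets $A$. Our argument needs the slopes in condition (S2) below to be exactly $0$ or $1$, and this is a feature of lattices.
\end{remark}

\subsection{Background on projections}

Let $K\subset\R^2$ be a Borel set of dimension $t$. By theorems of Kaufman \cite{Ka} and Falconer \cite{Fa}, the directions in which the projection of $K$ has dimension below $\min\{t,1\}$ form a set of dimension at most $1-|t-1|$. Orponen and Shmerkin \cite{OS} improved Kaufman's bound for larger drops in dimension, and Ren and Wang \cite{RW} then found the sharp estimate for every drop.

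In $\R^N$ the one-parameter families $\{\Pi_x\}$ are much harder, since $L^2$ methods no longer give the almost sure dimension. Their study goes back to F\"assler and Orponen \cite{FO}. Gan, Guo and Wang \cite{GGW} used decoupling to prove that $\Hd\Pi_x(K)=\min\{\Hd K,k\}$ for Lebesgue almost every $x$. The preprints \cite{OS2,CSWZ} study Furstenberg problems for $k$-planes, and the second also treats restricted projections with fractal parameter sets. We do not use these results.

Theorem \ref{t:main} says that for lattices, which are the usual source of extremal examples, the planar bound $1-|t-k|$ persists in every dimension and rank, as long as it is at least $\frac12$. For $k=N-1$ and $t<k$, the bound is sharp by the second part of Theorem \ref{t:curves}.

\subsection{Background on approximation on curves}

Kleinbock and Margulis \cite{KM} proved that $\mathcal S_f(\lambda)$ is Lebesgue null for $\lambda>1/n$. Its dimension for planar curves was found in \cite{BDV,VV}. In higher dimensions, Beresnevich \cite{Be} proved for analytic curves, and Beresnevich, Vaughan, Velani and Zorin \cite{BVVZ} for smooth non-degenerate curves, that
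\begin{equation}\label{e:lower}
\Hd\mathcal S_f(\lambda)\ge\frac{n+1}{1+\lambda}-(n-1),\qquad\frac1n\le\lambda<\frac3{2n-1}.
\end{equation}
Equality in this range was conjectured in \cite{Be}; see also \cite{BY}.

For general curves with $n\ge3$, the upper bounds known to us are those of Beresnevich and Yang \cite{BY} and of Schindler, Srivastava and Technau \cite{SST}. They apply in a short interval to the right of $1/n$. For the curve $(x,\dots,x^n)$, Badziahin \cite{Ba1,Ba2} reached $\lambda\le2/(2n-1)$, and the whole range when $n=3$. In our approach, $3/(2n-1)$ is the exponent at which the exceptional set stops branching at a majority of scales.

\subsection{Proof strategy}

Let $F(y_0,\dots,y_{N-1})$ measure the branching of $\Lambda$ when the coordinate along $e_j(x)$ is known to precision $\delta^{y_j}$. In the limit $\delta\to0$, the function $F$ is submodular, and its partial derivatives equal $0$ or $1$. Call $a$ \emph{active} if $X$ contains two points at distance about $\delta^a$. Comparing the frames at these points shows that $\partial_{j+1}F\le\partial_jF$ whenever the gap $y_j-y_{j+1}=a$ is active and is the largest gap of $y$.

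We restrict $F$ to arithmetic progressions $y_j=z-ja$, and regard $z$ as position and $a$ as time. One may then picture $\partial_jF$ as the density of particles of speed $j$. At active times, a particle of speed $j$ must be accompanied by particles of all lower speeds. Theorem \ref{t:main} becomes a minimum principle for this evolution, Theorem \ref{t:min}.

The minimum principle is easy if nearly all times are active (Section \ref{s:progressions}). The main point, in Section \ref{s:trading}, is that a short active period at the \emph{beginning} of the evolution pays for a short inactive period at the \emph{end}. Since $s>\frac12$, inactive periods can be matched with earlier active ones like nested brackets. This gives the induction in Section \ref{s:combining}.

Several ingredients have precedents.
\begin{itemize}
\item Cutting a branching function where it touches a line is the multi-scale method of \cite{KS,OS,RW}.
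\item Piecewise linear models of lattices come from the parametric geometry of numbers \cite{SS,DFSU}.
\item Submodularity for boxes adapted to a flag is central in the multislicing method of B\'enard and He \cite{BH}. The genericity forced by an active scale also underlies \cite{KM}.
\item Reusing an initial segment of a dense set in every block is an idea from the sumset theorems of Besicovitch and Mann \cite{Bes,Ma}.
\item The identity \eqref{e:production} resembles the entropy production bounds for conservation laws in \cite{LPT}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Implicit constants may depend on $N$ and the frame. We write $|P|_\delta$ for the $\delta$-covering number of $P$. As in \cite{OS}, a bounded non-empty set $P$ is a \emph{$(\delta,s,C)$-set} if $|P\cap Q|_\delta\le Cr^s|P|_\delta$ for all cubes $Q$ of side $r\in[\delta,1]$. In that case $|P|_r\gtrsim C^{-1}r^{-s}$ for these $r$.

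The standard basis vectors are $\bu_j$, and $\one$, $\one_{<J}$, $\one_{\ge J}$ are the sums of all $\bu_j$, of those with $j<J$, and of those with $j\ge J$. The \emph{gaps} of a vector $y$ are the numbers $y_j-y_{j+1}$. Coordinatewise minima and maxima are denoted by $\wedge$ and $\vee$, and $u^\pm=\max\{\pm u,0\}$. A function $F$ is \emph{submodular} if
\[
F(y\wedge y')+F(y\vee y')\le F(y)+F(y').
\]
Thus the increment of $F$ caused by raising some variables can only decrease if other variables are raised first.

\subsection{Frames}

Picard iteration of the Frenet equations shows that for $|x-x'|$ small, the numbers $M_{ji}=e_j(x')\cdot e_i(x)$ satisfy
\begin{equation}\label{e:frame}
|M_{ji}|\lesssim|x-x'|^{|i-j|}\quad\text{and}\quad|M_{j,j+1}|\sim|x-x'|.
\end{equation}
A Frenet frame listed in reverse order is again a Frenet frame.

\subsection{Lattice points}

For a lattice $\Lambda$, write $\#K$ for the cardinality of $\Lambda\cap K$.

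\begin{lemma}\label{l:lattice}
Let $K,K'\subset\R^N$ be symmetric convex bodies.
\begin{enumerate}
\item[(i)] If $K$ is covered by $M$ translates of $K'$, then $\#K\lesssim M\,\#K'$.
\item[(ii)] $\#K\cdot\#K'\lesssim\#(K+K')\cdot\#(K\cap K')$.
\item[(iii)] If $V=\operatorname{span}(\Lambda\cap K)$, then $\#K\sim\operatorname{vol}_V(K\cap V)/\operatorname{covol}(\Lambda\cap V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A translate of $\frac12K'$ contains at most $\#K'$ lattice points, and $O(1)$ such translates cover $K'$. This gives (i). Each fibre of the addition map on $(\Lambda\cap K)\times(\Lambda\cap K')$ has at most $\#(2(K\cap K'))$ elements, which with (i) gives (ii). Part (iii) is standard; see \cite[Chapter 3]{TV}.
\end{proof}

\section{Discretising the main results}

\begin{proof}[Proof of Theorem \ref{t:flags}, assuming Theorem \ref{t:main}]
Call the set in question $W$, and put $t_0=N/(1+\lambda)$. The claim is trivial if $t_0\ge k$. As $W$ decreases with $\lambda$, we may assume that $k-\frac12\le t_0<k$.

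Suppose that $\Hd W>s>t_0-k+1$. For $Q\in2^{\mathbb N}$, let $X_Q$ be the set of $x$ admitting $v\in\Z^N$ with $Q\le|v|<2Q$ and $|\Pi_xv|\le Q^{-\lambda}$. Since $W\subset\limsup X_Q$, we have $\mathcal H^s_\infty(X_Q)\ge(\log Q)^{-2}$ for infinitely many $Q$. Fix such a $Q$, and a dyadic $\delta\sim Q^{-1-\lambda}$. A bounded set of $s$-dimensional Hausdorff content $\kappa>0$ contains a $(\delta,s,O(1/\kappa))$-set \cite[Proposition 2.4]{OS}. So $X_Q$ contains a $(\delta,s,O(\log^2Q))$-set $X$.

Choose $\gamma\in(0,\lambda)$ so small that $t=(1+\gamma)t_0$ satisfies $t<k$ and $t-k+1<s$. Let $\Lambda=Q^{-1-\gamma}\Z^N$. Then $A=\Lambda\cap B(0,1)$ is a $(\delta,t,O(1))$-set with $\sim\delta^{-t}$ points. Let $x\in X$, with $v$ as above. The lattice vectors $mQ^{-1-\gamma}v$, for $0\le m\le Q^\gamma$, have length at most $2$, and their projections have length $\lesssim\delta$. Adding them to the points of $A$ shows that
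\[
|\Pi_x(A)|_\delta\lesssim Q^{-\gamma}\,\#B(0,3)\lesssim\delta^{\gamma/(1+\lambda)-t}.
\]
For large $Q$, this contradicts Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:curves}]
By countable stability, we may assume that $I$ is compact and that the determinant has no zeros. Let $g=(1,f)$ and $N=n+1$. The Gram--Schmidt process applied to $g,g',\dots,g^{(n)}$ gives a Frenet frame. The last vector is $C^1$ because it is determined by the others. Reverse the order and take $k=n$. Then $\Pi_x$ is the projection to $g(x)^\perp$.

If $|qf(x)-p|<q^{-\lambda}$, then $v=(q,p)$ satisfies $|\Pi_xv|\le|v-qg(x)|\lesssim|v|^{-\lambda}$. Theorem \ref{t:flags}, applied with exponents increasing to $\lambda$, gives the upper bound. The equality now follows from \eqref{e:lower}.
\end{proof}

\section{Branching systems and a minimum principle}

Until Section \ref{s:proof} there are no lattices. We fix a closed set $B\subset[0,1]$ of \emph{active times}, and we label the $N$ coordinates by $j\in\{-p,\dots,q\}$, where $p,q\ge0$.

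\begin{definition}
Let $\tau\ge0$. A continuous function $F\colon\R^N\to\R$ is a \emph{$\tau$-system} if the following hold.
\begin{enumerate}
\item[(S1)] $F$ is submodular.
\item[(S2)] On each line parallel to a coordinate axis, $F$ is piecewise affine with slopes in $\{0,1\}$, and the slope changes from $1$ to $0$ at most $N$ times.
\item[(S3)] Fix $j$, and fix all variables other than $y_j,y_{j+1}$. Then $\partial_{j+1}F\le\partial_jF$ at almost every $(y_j,y_{j+1})$ for which all gaps of $y$ are non-negative and $y_j-y_{j+1}$ lies in $B$, exceeds $\tau$, and exceeds all other gaps.
\end{enumerate}
\end{definition}

A $\tau$-system is also a $\tau'$-system for $\tau'\ge\tau$, and so are its translates by multiples of $\one$. The $\tau$-systems with $F(0)=0$ are compact under locally uniform convergence. Indeed, (S1) and (S2) pass to limits, and so does (S3), because derivatives converge weakly on each coordinate plane.

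\begin{lemma}[Truncation]\label{l:trunc}
Let $y^-\le y^+$ be vectors with all gaps in $[0,\tau]$, and let $F$ satisfy (S1)--(S3) on the box $[y^-,y^+]$. Then
\[
y\mapsto F\big((y\vee y^-)\wedge y^+\big)+\sum_j(y_j-y_j^+)^+
\]
is a $\tau$-system.
\end{lemma}

\begin{proof}
The slope in $y_j$ is $0$ below $y_j^-$ and $1$ above $y_j^+$, so (S1) and (S2) persist. In (S3) we may assume that $y_{j+1}>y^-_{j+1}$ and $y_j<y_j^+$. Since $y_j-y_{j+1}>\tau$, both coordinates then lie strictly inside the box. Every gap of $(y\vee y^-)\wedge y^+$ is non-negative, and is at most the larger of $\tau$ and the corresponding gap of $y$. So (S3) for $F$ applies.
\end{proof}

Fix $b\in(0,1)$. Put $b_j=1$ for $j<0$, $b_0=b$, and $b_j=0$ for $j>0$. Given a system $F$, define
\[
\Phi(y)=F(y)-\sum_jb_jy_j,\qquad\bp(z,a)=(z-ja)_j,\qquad\Phi(z,a)=\Phi(\bp(z,a)).
\]
The function $\Phi$ is submodular. It is non-increasing in $y_j$ for $j<0$, and non-decreasing in $y_j$ for $j>0$. Hence $\Phi(z,a)$ is non-increasing and $N^2$-Lipschitz in $a$.

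The \emph{dual} of $F$ is $F^*(y)=F((-y_{-j})_j)+\sum_jy_j$. This is again a $\tau$-system, with $p$ and $q$ interchanged. If $b$ is replaced by $1-b$, then $\Phi^*(z,a)=\Phi(-z,a)$. So every statement about positive indices has a mirror image about negative ones.

For $\tau\le a$, we say that $\mathrm M(\tau,a)$ holds if every $\tau$-system satisfies
\[
\inf_z\Phi(z,a)\ge\inf_z\Phi(z,\tau).
\]
Note that $\mathrm M(\tau,a)$ and $\mathrm M(a,a')$ imply $\mathrm M(\tau,a')$. Also, $\mathrm M(\tau,a)$ implies $\mathrm M(\tau,a')$ for $\tau\le a'\le a$.

\begin{thm}[Minimum principle]\label{t:min}
Let $s>\max\{b,1-b\}$, and assume that $|B\cap[0,a]|\ge sa$ for all $a\in[0,1]$. Then $\mathrm M(0,1)$ holds.
\end{thm}

\section{Systems along arithmetic progressions}\label{s:progressions}

Let $D_jF\in\{0,1\}$ be the right derivative of a $\tau$-system $F$ in the variable $y_j$. It exists everywhere, and is non-increasing in the other variables. Put
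\[
\alpha_j(z,a)=D_jF(\bp(z,a)).
\]
The vectors $\bp(z,a)$ form a null set on which all gaps are tied, so (S3) does not apply to them directly. Submodularity repairs this.

\begin{lemma}\label{l:ties}
For almost every $(z,a)$ with $a>\tau$,
\begin{equation}\label{e:chain}
\partial_z\Phi(z,a)=\sum_j(\alpha_j-b_j),\qquad\partial_a\Phi(z,a)=-\sum_jj(\alpha_j-b_j).
\end{equation}
For almost every such point with $a\in B$, we have $\alpha_{j+1}\le\alpha_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $G$ be a mollification of $F$ by a non-negative kernel. For $i\ne j$, put $m_{ij}=-\partial_i\partial_jG\ge0$. The operator $\partial_a+j\partial_z$ maps the $i$th coordinate of $\bp$ to $j-i$. Hence, for any fixed $\omega\in\R^N$,
\begin{equation}\label{e:production}
-\sum_jj(\partial_a+j\partial_z)\big[\partial_jG(\bp+\omega)\big]=\sum_{i<j}(j-i)^2m_{ij}(\bp+\omega).
\end{equation}
Integrate against a test function $\psi(z,a)\ge0$. Since $0\le\partial_jG\le1$, integration by parts gives $\int m_{ij}(\bp+\omega)\psi\le C_\psi$, uniformly in $\omega$ and in the mollification. With $w_j=\one-\bu_j$, it follows that
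\[
\int\big[\partial_jG(\bp-\rho w_j)-\partial_jG(\bp+\rho w_j)\big]\psi\lesssim C_\psi\rho,\qquad\rho>0.
\]
Now $\partial_jG$ is an average of small translates of $D_jF$. A small translation is the sum of a multiple of $\one$, which only shifts $z$, and a vector whose $j$th coordinate vanishes. Using the monotonicity of $D_jF$, and letting the mollification scale tend to zero, we get
\[
\int\big[D_jF(\bp-\tfrac\rho2w_j)-D_jF(\bp+\tfrac\rho2w_j)\big]\psi\lesssim C_\psi\rho.
\]
By monotonicity again, for almost every $(z,a)$,
\begin{equation}\label{e:trace}
D_jF(\bp(z,a)+\omega)\to\alpha_j(z,a)\quad\text{as }\omega\to0\text{ with }\omega_j=0.
\end{equation}

To compute $F(\bp(z+h,a))-F(\bp(z,a))$, change one coordinate at a time. The $j$th term is an integral over $u\in[0,h]$, whose integrand lies between the two numbers $D_jF(\bp(z+u,a)\pm Chw_j)$. By \eqref{e:trace}, the difference quotients converge in $L^1_{\mathrm{loc}}$ to $\sum_j\alpha_j$. The derivative in $a$ is found in the same way. This proves \eqref{e:chain}.

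Finally, fix $j$, and consider small vectors $\omega$ with $\omega_j=\omega_{j+1}=0$ whose other gaps are negative. By (S3) and Fubini's theorem, for almost every such $\omega$ we have $D_{j+1}F\le D_jF$ at $\bp(z,a)+\omega$, for almost every $(z,a)$ with $a\in B$ and $a>\max\{\tau,2|\omega|\}$. Let $\omega\to0$ along a sequence, and use \eqref{e:trace}.
\end{proof}

We call a line in the $(z,a)$-plane on which $z-ja$ is constant a \emph{$j$-line}. By \eqref{e:chain}, on almost every $j$-line the derivative of $\Phi$ with respect to $a$ is
\begin{equation}\label{e:line}
\sum_i(j-i)(\alpha_i-b_i).
\end{equation}

\begin{lemma}[Dense activity]\label{l:dense}
Let $c=\min\{b,1-b\}$ and $\e_0=c/(2N^2)$. If $|[\tau,u]\setminus B|\le\e_0(u-\tau)$ for all $u\in[\tau,a]$, then $\mathrm M(\tau,a)$ holds.
\end{lemma}

\begin{proof}
Let $\mu=\inf_z\Phi(z,\tau)$, and put
\[
h(u)=c|B\cap[\tau,u]|-N^2|[\tau,u]\setminus B|\ge0.
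\]
For $j\ne0$, let $\Omega_j$ be the closed essential support of $\alpha_j-b_j$ in $\R\times[\tau,a]$. We claim that $\Phi(z,u)\ge\mu+h(u)$ on $\Omega_j$. By duality it suffices to treat $j>0$, and we use downward induction on $j$. By continuity, it suffices to treat almost every point $(z,u)$ with $\alpha_j(z,u)=1$.

Follow the $j$-line through $(z,u)$ backwards, until the first time $u_0$ at which it meets $\bigcup_{i>j}\Omega_i$. Put $u_0=\tau$ if this never happens. At time $u_0$ we have $\Phi\ge\mu+h(u_0)$, by induction or by the definition of $\mu$. Let $P(v)$ be the vector $\bp$ at the point of this line with time $v$. For almost every $v\in(u_0,u)$, we have $D_iF(P(v))=0$ for all $i>j$.

We check that $D_jF(P(v))=1$ for $v\in(u_0,u)$. Let $R(v)$ agree with $P(u)$ in the coordinates $i\le j$, and with $P(v)$ in the others. Then $R(v)\ge P(v)$, with equality in the coordinates $i\ge j$. As $v$ decreases, submodularity shows that $F(R(v))$ grows at rate at most
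\[
\sum_{i>j}(i-j)D_iF(R(v))\le\sum_{i>j}(i-j)D_iF(P(v)),
\]
which vanishes almost everywhere. So $F(R(v))=F(P(u))$. By submodularity, this equality survives raising the $j$th coordinate on both sides. Hence
\[
D_jF(P(v))\ge D_jF(R(v))=D_jF(P(u))=1.
\]

By Lemma \ref{l:ties}, at almost every active time in $(u_0,u)$ we therefore have $\alpha_i=1$ for all $i\le j$. At these times \eqref{e:line} is at least $1-b$, and at other times it is at least $-N^2$. Integrating proves the claim.

Outside the closed set $\bigcup_{j\ne0}\Omega_j$, the function $\Phi$ is locally independent of time, by \eqref{e:chain}. Starting from $(z,a)$, decrease the time until this set or the time $\tau$ is reached. This gives $\Phi(z,a)\ge\mu$.
\end{proof}

The next lemma will show that $\Phi$ is steep at the ends of an extremal interval.

\begin{lemma}[Corners]\label{l:corner}
Let $F$ be a $\tau$-system, where $\tau$ is a right density point of $B$. Let $y^-=\bp(r,\tau)$ and $J\ge1$. Assume that $y_j>y^-_j$ for $j<J$, that $y_j=y^-_j$ for $j\ge J$, and that $F(y+h\one_{\ge J})>F(y)$ for all $h>0$. Then, for vectors $u\ge0$ supported on $\{j<J\}$,
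\[
F(y^-+u)-F(y^-)\ge\sum_ju_j-o(|u|)\qquad\text{as }u\to0.
\]
\end{lemma}

\begin{proof}
There are $l\ge J$ and $\Delta>0$ such that $D_lF(y^-+\Delta\one_{<l})=1$. Otherwise, starting from $y$, we could raise the coordinates $J,J+1,\dots,q$ in turn by positive amounts without changing $F$, contrary to the assumption. Indeed, when the turn of $l$ comes, all lower coordinates exceed those of $y^-$ by some $\Delta>0$.

Let $\zeta<\Delta$ be small, and let $G$ be the truncation of $F$ to $[y^-,y^-+\zeta\one]$. For $\xi\in(0,\zeta^2)$, consider the $l$-line given by the vectors
\[
P(v)=\big(y_j^-+\xi+(l-j)v\big)_j,\qquad\zeta^2\le v\le\zeta.
\]
The point $P(v)$ has time $\tau+v$. Its coordinates $j>l$ lie below the box, so $D_jG(P(v))=0$ for $j>l$. By (S2) and monotonicity, $D_lG(P(v))=1$.

For a typical $\xi$, Lemma \ref{l:ties} gives $D_jG(P(v))=1$ for all $j<l$ and almost all $v$ with $\tau+v\in B$. Therefore
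\[
G(P(\zeta))-G(P(\zeta^2))\ge\zeta\sum_{j<l}(l-j)-o(\zeta).
\]
Up to $O(\zeta^2)$, the left side equals $F(y^-+\zeta\one_{<l})-F(y^-)+\zeta\sum_{j<l}(l-j-1)$. So the desired inequality holds for $u=\zeta\one_{<l}$. Since $\sum_ju_j-F(y^-+u)$ is non-decreasing in $u$, the lemma follows.
\end{proof}

\section{Trading active scales for inactive scales}\label{s:trading}

Put $s_0=\max\{b,1-b\}$ and $\theta=(1-s_0)/s_0\le1$. Fix $\ell>0$, and define the closed set
\[
E=\{\tau\in B:|[\tau,\tau+u]\setminus B|\le\e_0u\text{ for all }u\in[0,\ell]\}.
\]
By Lemma \ref{l:dense}, $\mathrm M(\tau,\tau+\ell)$ holds for every $\tau\in E$.

\subsection{Windows}

Let $W=[r,r']$ be an interval, called a \emph{window}. To \emph{confine} a $\tau$-system to $W$ at time $\tau$ is to truncate it to $[\bp(r,\tau),\bp(r',\tau)]$. We call a system \emph{confined} if this operation does not change it. For $z\in W$ and $a\ge\tau$, the new value of $\Phi(z,a)$ after confining is the old value of $\Phi$ at the \emph{apex}
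\begin{equation}\label{e:apex}
\big(\bp(z,a)\vee\bp(r,\tau)\big)\wedge\bp(r',\tau).
\end{equation}
For a confined system, the monotonicity properties of $\Phi$ show that $\inf_z\Phi(z,a)$ is attained in $W$. Its \emph{defect} is
\[
V=\min_z\Phi(z,\tau)-\min_z\Phi(z,a)\ge0.
\]
Let $K(\tau,a)$ be the supremum of $V/|W|$ over all windows and all $\tau$-systems confined to them. It is non-decreasing in $a$.

Confining a system to $[z-N(a-\tau),z+N(a-\tau)]$ does not change $\Phi(z,a)$. So $\mathrm M(\tau,a)$ is equivalent to $K(\tau,a)=0$, and only windows of length at most $2N(a-\tau)$ matter.

If $\tau\in E$ and $|W|\le\ell$, then the defect is zero, because \eqref{e:apex} does not depend on $a$ once $a\ge\tau+\ell$. By compactness, if $\tau\in E$ and $K(\tau,a)>0$, then the supremum is attained, and every maximiser has $|W|>\ell$.

\begin{prop}\label{p:step}
Let $\tau\in E$ be a right density point of $B$, and let $a>\tau$. Then
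\[
K(\tau+\e,a-\theta\e)\ge K(\tau,a)-o(\e)\qquad\text{as }\e\downarrow0.
\]
\end{prop}

\begin{proof}
We may assume that $K=K(\tau,a)>0$. Take a maximiser $F$ whose window $W=[r,r']$ is as short as possible. Translate it so that $\Phi(\cdot,a)$ attains its minimum at $0\in W$, and let $y$ be the apex \eqref{e:apex} with $z=0$. Write
\[
y^-=\bp(r,\tau),\qquad y^+=\bp(r',\tau),\qquad m=\min_z\Phi(z,\tau).
\]
Thus $V=m-\Phi(y)=K|W|$. Put $T=a-\tau$, $J=\lceil-r/T\rceil$ and $J'=\lceil r'/T\rceil$. Then $y_j=y_j^-$ exactly for $j\ge J$, and $y_j=y_j^+$ exactly for $j\le-J'$.

\smallskip
\emph{Step 1: the value $m$ is attained only at endpoints of $W$.} Suppose that $\Phi(\rho,\tau)=m$ with $r<\rho<r'$. By duality, assume that $\rho\le0$. Put $P=\bp(\rho,\tau)$. The vector $y\vee P$ is an apex for the window $[\rho,r']$, so
\[
\Phi(y\vee P)\ge m-K(r'-\rho).
\]
The vector $y\wedge P$ agrees, in the coordinates $j\le0$, with the apex for the window $[r,\rho]$ and $z=\rho$. In the other coordinates it is at least as large. So
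\[
\Phi(y\wedge P)\ge m-K(\rho-r).
\]
By submodularity, the two left sides add up to at most $\Phi(y)+m=2m-K|W|$. Both inequalities are therefore equalities, and $[\rho,r']$ gives a maximiser with a shorter window. This is a contradiction.

\smallskip
\emph{Step 2: if $J\ge1$, then Lemma \ref{l:corner} applies to $y$.} Otherwise $F(y+h\one_{\ge J})=F(y)$ for small $h>0$. Confining $F$ to $[r+h,r']$ would then shorten the window without reducing the defect, which is impossible. In particular, $J\le q$.

\smallskip
\emph{Step 3: a competitor.} Define
\[
x=(J'\theta+J)\e,\qquad x'=(J\theta+J')\e,\qquad W'=[r+x,r'-x'].
\]
Let $y'$ be the apex for the window $W'$, the times $\tau+\e$ and $a-\theta\e$, and the point $z=(J'-J)\theta\e\in W'$. For small $\e$, the displacement $v=y'-y$ is
\begin{equation}\label{e:v}
v_j=\begin{cases}
x-j\e,&j\ge J,\\
(J'-J+j)\theta\e,&-J'\le j\le J,\\
-x'-j\e,&j\le-J'.
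\end{cases}
\end{equation}
The formulae agree where they overlap. Let $\rho=\rho(\e)$ minimise $\Phi(\cdot,\tau+\e)$ on $W'$.

It suffices to show that, along a subsequence of any sequence $\e\to0$, confining $F$ to some subwindow of $W$ at time $\tau+\e$ gives defect at least $V-o(\e)$ at time $a-\theta\e$. By Step 1, we may assume that $\rho$ converges to an endpoint of $W$ at which $m$ is attained. The construction is symmetric under duality, so assume that $\rho\to r$.

\smallskip
\emph{Step 4: the case $J\ge1$.} Put
\[
\Delta=F\Big(y+\sum_{j\ge J}v_j^+\bu_j\Big)-F(y).
\]
Since $F$ is confined, lowering a coordinate $j>0$ below $y_j^-$ has no effect on $\Phi$. Pass from $y$ to $y'$ by moving the coordinates $j\ge J$ first. The slope of $\Phi$ in $y_j$ lies in $[-b_j,1-b_j]$, so
\begin{equation}\label{e:cost}
\Phi(y')\le\Phi(y)+\Delta+\sum_{j<J}\big((1-b_j)v_j+v_j^-\big).
\end{equation}

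Next write $\rho=r+x+\xi$ with $\xi\ge0$. The displacement from $y^-$ to $\bp(\rho,\tau+\e)$ is $(x+\xi-j\e)_j$. This time, move the coordinates $j<J$ first, and apply Lemma \ref{l:corner}. These coordinates are still below those of $y$. By submodularity, moving the remaining ones then increases $F$ by at least $\Delta$. Hence
\[
\Phi(\rho,\tau+\e)\ge m+\Delta+\sum_{0\le j<J}(1-b_j)(x+\xi-j\e)-o(\e+\xi).
\]
The term $(1-b)\xi$ absorbs the error $o(\xi)$. For $0\le j<J$ we have $x-j\e-v_j=(J-j)(1+\theta)\e$. Subtracting \eqref{e:cost}, we find
\begin{equation}\label{e:net}
\Phi(\rho,\tau+\e)-\Phi(y')\ge V+(1+\theta)\e\sum_{0\le j<J}(1-b_j)(J-j)-\sum_{j<J}v_j^--o(\e).
\end{equation}

By \eqref{e:v} and $\theta\le1$, we have $v^-_{-J'+i}\le(J-|i|)^+\theta\e$ whenever $-J'+i<J$. So
\[
\sum_{j<J}v_j^-\le J^2\theta\e.
\]
On the other hand, $1+\theta=\theta/(1-s_0)$, and $1-s_0\le\min\{1-b,\frac12\}$. So the first sum in \eqref{e:net} contributes
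\[
\frac{\theta\e}{1-s_0}\Big((1-b)J+\frac{J(J-1)}2\Big)\ge\theta\e\big(J+J(J-1)\big)=J^2\theta\e.
\]
Thus the window $W'$ gives defect at least $V-o(\e)$.

\smallskip
\emph{Step 5: the case $J=0$.} Now $r=0$ and $\Phi(y^-)=m$. We use the window $[\rho,r'-x']$. Let $Z=\bp(\rho,\tau+\e)$, and let $y''$ be the apex for this window, the times $\tau+\e$ and $a-\theta\e$, and $z=\rho$. The defect is at least $\Phi(Z)-\Phi(y'')$.

The vectors $Z\le y''$ agree in the coordinates $j\ge0$. For $j<0$ we have $y''_j\ge y_j$, because $\rho\ge J'\theta\e$ and $x'=J'\e$. Let $\hat Z$ and $\hat y$ be obtained from $Z$ and $y''$ by replacing the coordinates $j\ge0$ with those of $y^-$. Since $F$ is confined and submodular,
\[
\Phi(Z)-\Phi(y'')\ge\Phi(\hat Z)-\Phi(\hat y)\ge\Phi(\hat Z)-\Phi(y).
\]
Finally, confining $F$ to $[0,\ell]$ at time $\tau$ gives defect zero, so $\Phi(y^-+\ell\one_{<0})\ge m$. For small $\e$, the negatively indexed coordinates of $\hat Z$ are below those of $y^-+\ell\one_{<0}$. Hence $\Phi(\hat Z)\ge m$, and the defect is at least $V$.
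\end{proof}

We now integrate Proposition \ref{p:step}. A component of $\R\setminus E$ is called \emph{long} if its length exceeds $\ell$.

\begin{prop}\label{p:trade}
Let $\tau_0\le\tau_1$ be points of $E$ with no long component between them, and let $a_1\ge\tau_1$. If $\mathrm M(\tau_1,a_1)$ holds, then so does
\[
\mathrm M\big(\tau_0,\ a_1+\theta|E\cap[\tau_0,\tau_1]|\big).
\]
\end{prop}

\begin{proof}
Put $a(\tau)=a_1+\theta|E\cap[\tau,\tau_1]|$ and $C=2N/\ell$. For $\tau\in E\cap[\tau_0,\tau_1]$, define
\[
g(\tau)=e^{C\tau}K(\tau,a(\tau)).
\]
Extend $g$ to each complementary interval by its value at the left endpoint.

Let $\tau<\tau'\le\tau+\ell$ be points of $E\cap[\tau_0,\tau_1]$. A system confined to $W$ at time $\tau$ is confined at time $\tau'$ to the $N(\tau'-\tau)$-neighbourhood of $W$. By $\mathrm M(\tau,\tau')$, its defect does not decrease when the initial time is changed to $\tau'$. Maximisers have $|W|>\ell$, so
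\[
K(\tau',a(\tau))\ge e^{-C(\tau'-\tau)}K(\tau,a(\tau)).
\]
Since $\Phi$ is Lipschitz in time, we also have
\[
K(\tau',a(\tau'))\ge K(\tau',a(\tau))-N^2\ell^{-1}|E\cap[\tau,\tau']|.
\]
Together these show that $g(\tau)+C'\tau$ is non-decreasing on $[\tau_0,\tau_1]$, for some constant $C'$.

In particular $g$ is differentiable almost everywhere, and $g(\tau_1)-g(\tau_0)\ge\int g'$. Off $E$ we have $g'=0$. Almost every $\tau\in E$ is a density point of $E\subset B$. At such a point, Proposition \ref{p:step} and the inequality $a(\tau+\e)\ge a(\tau)-\theta\e$ give $g'(\tau)\ge0$, if the derivative exists. So $g(\tau_0)\le g(\tau_1)=0$.
\end{proof}

\section{Combining the scales}\label{s:combining}

\begin{proof}[Proof of Theorem \ref{t:min}]
Let $\Gamma$ be the union of the long components. Say that an interval $[\tau,a]$ with $\tau\in E$ is \emph{admissible} if
\[
H(u):=(1-s_0)|E\cap[\tau,u]|-s_0|\Gamma\cap[\tau,u]|\ge0\qquad\text{for all }u\in[\tau,a].
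\]
We claim that $\mathrm M(\tau,a)$ holds for every admissible interval. The proof is by induction on the number of long components meeting $(\tau,a)$. If there are none, we concatenate finitely many instances of Lemma \ref{l:dense}.

Otherwise, let $(d,d')$ be the last of these components. By the case just treated and concatenation, we may assume that $d<a\le d'$. Call the right endpoints of the earlier long components \emph{valleys}; they belong to $E$. The function $H$ decreases on $\Gamma$ and is non-decreasing elsewhere. Let $h$ be the least value of $H$ at $d$ and at the valleys. Note that $H(d)>H(a)$.

If $h\le H(a)$, then $h$ is attained at a valley. This valley splits $[\tau,a]$ into two admissible intervals, each meeting fewer long components, and we are done.

If $h>H(a)$, let $\tau_1$ be the first time at which $H=h$. It lies in $E$, and no long component lies between $\tau$ and $\tau_1$. Choose $a_1\in[d,a)$ with $H(a_1)=h$. Then $H\ge h$ on $[\tau_1,a_1]$. Either $a_1=d$, or $h$ is attained at a valley which splits $[\tau_1,a_1]$ as before. In both cases $\mathrm M(\tau_1,a_1)$ holds by induction. Moreover,
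\[
s_0(a-a_1)=h-H(a)\le h=(1-s_0)|E\cap[\tau,\tau_1]|.
\]
So Proposition \ref{p:trade} gives $\mathrm M(\tau,a)$, and the claim follows.

Now fix a small $\xi>0$. By the Lebesgue density theorem, we may choose $\ell$ so that $|B\setminus E|\le\xi$. Let $\tau$ be the largest minimiser of $|E\cap[0,u]|-s_0u$ over $u\in[0,1]$. This function vanishes at $0$ and is at least $(s-s_0)u-\xi$. Hence $\tau\le\xi/(s-s_0)<1$. By the choice of $\tau$, it belongs to $E$, and $[\tau,1]$ is admissible. So every $0$-system satisfies
\[
\inf_z\Phi(z,1)\ge\inf_z\Phi(z,\tau)\ge\inf_z\Phi(z,0)-N^2\xi/(s-s_0).
\]
Let $\xi\to0$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Suppose that the theorem fails for some $t,s,\eta$. Then there are counterexamples $\Lambda,X$ along a sequence with $\delta\to0$ and $\e\to0$. Below, $o(1)$ refers to this sequence.

\subsection{The limit function}

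For $x\in X$ and $y\in[0,1]^N$, define
\[
R_x(y)=\{P\in\R^N:|P\cdot e_j(x)|\le\delta^{y_j}\text{ for all }j\},\qquad F_x(y)=\frac{\log\big(\#R_x(0)/\#R_x(y)\big)}{\log(1/\delta)}.
\]
The function $F_x$ is non-decreasing. By Lemma \ref{l:lattice}(i)--(ii), up to errors $o(1)$ it is $1$-Lipschitz in each variable and submodular. For any fixed accuracy, a bounded number of functions therefore approximate all the $F_x$. Let the accuracy tend to zero slowly, pigeonhole, and pass to a subsequence. This yields a submodular function $F$ on $[0,1]^N$, and sets $X'\subset X$ with $|X'|_\delta\ge\delta^{o(1)}|X|_\delta$, such that $F_x\to F$ uniformly for $x\in X'$.

The translates of $\Lambda\cap B(0,\rho)$ by a $3\rho$-separated subset of $A$ are disjoint. With Lemma \ref{l:lattice}(i), this shows that $|A|_{\delta^r}\lesssim\#R_x(0)/\#R_x(r\one)$. Also, a $\delta$-cube in the range of $\Pi_x$ receives at most $O(\#R_x(\one_{<k}))$ points of $A$. Our hypotheses therefore give
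\begin{equation}\label{e:data}
F(r\one)\ge tr\quad(0\le r\le1)\qquad\text{and}\qquad F(\one_{<k})\le\min\{t,k\}-\eta.
\end{equation}

\subsection{Active times}

Let $B\subset[0,1]$ be the closed set of subsequential limits of $\log|x-x'|/\log\delta$, where $x\ne x'$ lie in $X'$. For $u<u'$ we always have $|X'|_{\delta^{u'}}\lesssim\delta^{u-u'}|X'|_{\delta^u}$. If $[u,u']$ misses $B$, then eventually $X'$ has no distances in $[\delta^{u'},\delta^u]$, and so $|X'|_{\delta^{u'}}\lesssim|X'|_{\delta^u}$. Apply this to finitely many intervals which almost exhaust $[0,a]\setminus B$. Since $|X'|_{\delta^a}\ge\delta^{-sa+o(1)}$, we obtain
\begin{equation}\label{e:B}
|B\cap[0,a]|\ge sa,\qquad0\le a\le1.
\end{equation}

\subsection{Verification of (S2) and (S3)}

Fix all variables except $y_j$. The subspaces $V=\operatorname{span}(\Lambda\cap R_x(y))$ are nested, so they change at most $N$ times. While $V$ is constant, Lemma \ref{l:lattice}(iii) shows that $\#R_x(y)$ is comparable to a constant times the volume of a fixed symmetric convex body in $V$, intersected with the slab $\{|P\cdot e_j(x)|\le\delta^{y_j}\}$. This volume is comparable to $\min\{c_1,c_2\delta^{y_j}\}$ for some $c_1,c_2>0$. So on each of at most $N+1$ intervals, $F_x$ has slope $0$ and then slope $1$, up to errors $o(1)$. This gives (S2).

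For (S3), let $y$ have non-negative gaps, and assume that $a=y_j-y_{j+1}\in B$ is positive and exceeds all other gaps. Assume also that $y_j<1$, and let $h>0$ be small. Along a subsequence, choose $x,x'\in X'$ with $|x-x'|=\delta^{a+o(1)}$, and put
\[
K=R_x(y+h\bu_j),\qquad K'=R_{x'}(y+h\bu_j).
\]
By \eqref{e:frame}, $K+K'\subset\delta^{-o(1)}R_x(y)$. If $P\in K\cap K'$, then
\[
M_{j,j+1}\,P\cdot e_{j+1}(x)=P\cdot e_j(x')-\sum_{i\ne j+1}M_{ji}\,P\cdot e_i(x).
\]
Every term on the right has size at most $\delta^{y_j+h-o(1)}$. For $i<j$ this uses $h\le a$, and for $i\ge j+2$ it uses $y_{j+1}-y_{j+2}\le a-h$. Dividing by $|M_{j,j+1}|=\delta^{a+o(1)}$, we get
\[
K\cap K'\subset\delta^{-o(1)}R_x(y+h\bu_j+h\bu_{j+1}).
\]
Lemma \ref{l:lattice}(i)--(ii) now gives, in the limit,
\[
F(y+h\bu_j+h\bu_{j+1})-F(y+h\bu_j)\le F(y+h\bu_j)-F(y).
\]
Thus $\partial_{j+1}F\le\partial_jF$ wherever $F$ is differentiable in these two variables. This is (S3), with $\tau=0$.

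\subsection{Conclusion}

By Lemma \ref{l:trunc}, truncation to $[0,1]^N$ extends $F$ to a $0$-system on $\R^N$. Choose
\[
(p,b)=\begin{cases}(k-1,\ t-k+1),&t<k,\\(k,\ \min\{t-k,\tfrac12\}),&t>k.\end{cases}
\]
The case $t=k$ is excluded by the assumption on $s$. In both cases $b\in(0,1)$, $s>\max\{b,1-b\}$ and $p+b\le t$. Relabel the coordinates as $-p,\dots,N-1-p$.

By \eqref{e:data}, we have $\Phi(z,0)=F(z\one)-(p+b)z\ge0$ for $z\in[0,1]$. By the form of the truncation, the same holds for all $z\in\R$. So Theorem \ref{t:min} and \eqref{e:B} give $\Phi(z,1)\ge0$ for all $z$.

Take $z=1$ if $t<k$, and $z=0$ if $t>k$. In either case the first $k$ coordinates of $\bp(z,1)$ are at least $1$, and the others are at most $0$. Returning to the original labels, the definition of the truncation gives
\[
0\le\Phi(z,1)=F(\one_{<k})-\min\{t,k\}.
\]
This contradicts \eqref{e:data}, and proves Theorem \ref{t:main}. \qed

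\end{document}
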